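\documentclass{scrartcl}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eqdist}{\stackrel{\mathrm{law}}{=}}

\title{Absolute Continuity of the Limiting Spectral Law of Sparse Random Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $A_n$ be an $n\times n$ matrix with independent Bernoulli$(d/n)$ entries, where $d>1$ is fixed, and let $\mu_d$ be the limit of its empirical eigenvalue distribution. We prove that $\mu_d$ is the sum of an atom at zero and an absolutely continuous measure. The density is infinitely differentiable and strictly positive for $0<|z|<\sqrt d$, and it jumps from $(d-1)/(\pi d^2)$ to zero at $|z|=\sqrt d$. The proof differentiates a distributional fixed point equation and estimates the derivative in $L^2$.
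\end{abstract}

\section{Introduction}

Networks in neuroscience, ecology and computer science are often both directed and sparse. Their simplest model is the $n\times n$ matrix $A_n$ with independent Bernoulli$(d/n)$ entries. If $d\le n/2$ grows with $n$, the eigenvalues obey the circular law on the scale $\sqrt d$, see \cite{RT}. If $d$ is fixed, their empirical distribution still converges, by a theorem of Sah, Sahasrabudhe and Sawhney \cite{SSS}. The limit $\mu_d$ has no known closed form. It is encoded in the behaviour, as $\eta\downarrow0$, of the fixed point equation
\begin{equation}\label{eq:intro}
h~\eqdist~\Big(\eta+\sum_{j=1}^{N}h_j+\frac{|z|^2}{\eta+\sum_{j=1}^{N'}h_j'}\Big)^{-1},
\end{equation}
where $N,N'$ are Poisson$(d)$, the $h_j,h_j'$ are copies of $h$, and all of these are independent.

The limit $\eta\downarrow0$ is singular. At $\eta=0$ the equation has degenerate solutions with values in $\{0,\infty\}$, and the relevant solution may have infinite mean. To our knowledge it has remained open whether $\mu_d$ has an absolutely continuous part, whether it has a singular part away from zero, and whether its support has gaps. In this note we answer these questions for every $d>1$.

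The method comes from the work of Damek and Mentemeier \cite{DM} on linear smoothing equations, which builds on \cite{BG,Liu}. They first show that the characteristic function vanishes at infinity, and then differentiate the fixed point equation. The derivative solves a \emph{linear} equation in which the undifferentiated branches act as a damping factor. This gives an $L^2$ bound without negative moments, and Plancherel's theorem gives a density. We apply this scheme to the derivative in $|z|$ of the Laplace transform of $h$. The inversions in \eqref{eq:intro} become Hankel transforms, which are unitary, and the damping factor is $dq<1$, where $q$ is the extinction probability of the Poisson$(d)$ branching process. Two further arguments are needed: one excludes the degenerate solutions, and one excludes null vectors of the linear equation.

Equations of the type \eqref{eq:intro} are known in physics as cavity equations and have been solved numerically, see \cite{RP,MNR}. Asymptotically, all eigenvalues of $A_n$ but one lie in the disc of radius $\sqrt d$ \cite{BCN,Coste}, and the edge of the spectrum is the subject of the recent paper of Coste and Zhu \cite{CZ}. We claim no novelty for the recursion or for the value of the radius. For dense matrices with a variance profile, regularity and positivity of the limiting density were obtained in \cite{AEK} from the stability of a finite-dimensional equation. The undirected graph behaves differently, since its limiting law has a dense set of atoms \cite{Salez}. Of our tools, the Hankel transform is familiar from the Anderson model on trees \cite{Klein}, the analysis at $\eta=0$ is in the spirit of \cite{BLS}, and the quadratic form in Lemma \ref{lem:positive} is the Hessian of the Bethe entropy, whose concavity is due to Vontobel \cite{Vontobel}.

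Section \ref{sect:Results} describes $\mu_d$, states the results and gives two examples. Section \ref{sect:Proofs} contains the proofs.

\section{Statement of Results}\label{sect:Results}

\subsection{The limiting law}

Fix $d>1$ and let $q\in(0,1)$ be the smallest root of $q=e^{-d(1-q)}$. By convexity,
\begin{equation}\label{eq:dq} dq<1. \end{equation}
Consider the directed tree with root $o$ in which every vertex has, besides its parent, independent Poisson$(d)$ numbers of out-neighbours and of in-neighbours. Let $A$ be its adjacency operator and $\nu_z$ the expected spectral measure of $|A-z|$ at $\delta_o$.

We use the following known result. The empirical eigenvalue distribution of $A_n$ converges weakly in probability to a deterministic law $\mu_d$ \cite[Theorem 1.1]{SSS}, and $\mu_d$ is the Brown measure of $A$ (see the discussion after that theorem, and \cite[Lemma 9]{CZ} for details). That is,
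\begin{equation}\label{eq:Brown}
\mu_d=\frac1{2\pi}\Delta U,\qquad U(z):=\int\log s\ \nu_z(\dd s).
\end{equation}
For $\eta>0$ put $U_\eta(z):=\frac12\int\log(s^2+\eta^2)\,\nu_z(\dd s)$. Then $U_\eta\downarrow U$, pointwise and in $L^1_{\rm loc}$.

\subsubsection{The recursion on the doubled tree}

Replace each vertex $v$ by two vertices $v^+,v^-$. The operator
$$H=\begin{pmatrix}0&A-z\\ (A-z)^*&0\end{pmatrix}$$
is the adjacency operator of a weighted tree. It has an edge $u^+v^-$ of weight one for each $u\to v$, and an edge $v^+v^-$ of weight $-z$ for each $v$. On a tree, phases can be removed by a diagonal unitary, so we may replace $-z$ by $r=|z|$. In particular $U_\eta$, $U$ and $\mu_d$ are rotation invariant. Moreover $H=H_0+rJ$, where $\|J\|=1$ and $H_0$ belongs to a forest of Poisson Galton--Watson trees. Hence $H$ is a.s.\ essentially self-adjoint \cite{BLS}.

Put $\tau=r^2$ and write $\langle\delta_{o^-},(H-\imag\eta)^{-1}\delta_{o^-}\rangle=\imag h$. Then $0<h\le1/\eta$, and the Schur complement formula gives
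\begin{equation}\label{eq:rec}
h=\frac1{S+g},\qquad S=\eta+\sum_{j=1}^Nh_j,\qquad g=\frac{\tau}{S'},\qquad S'=\eta+\sum_{j=1}^{N'}h_j'.
\end{equation}
The variables are as in \eqref{eq:intro}, and the identities hold simultaneously for all $\tau,\eta>0$. Define
$$F(\tau):=\mu_d\big(\{|z|^2\le\tau\}\big),\qquad F_\eta(\tau):=\E\Big[\frac g{S+g}\Big]=\E\Big[\frac{\tau}{\tau+SS'}\Big].$$
We check in Lemma \ref{lem:F} that $F_\eta\to F$ in the sense of distributions. Our task is thus to control the derivatives of $F_\eta$ uniformly in $\eta$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Let $d>1$. Then
$$\mu_d(\dd z)~=~m_d\,\delta_0(\dd z)+\rho_d(|z|)\,\Ind\{0<|z|<\sqrt d\}\,\dd z,$$
where $\dd z$ is Lebesgue measure on $\C$, $m_d\ge1-(1-q)^2$, and $\rho_d$ is infinitely differentiable and strictly positive on $(0,\sqrt d)$.
\end{theorem}

We do not determine $m_d$ or the behaviour of $\rho_d$ at zero. At the other end, the density has an explicit limit.

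\begin{proposition}\label{prop:edge}
As $r\uparrow\sqrt d$,
$$\rho_d(r)=\frac{d-1}{\pi d^2}+O(\sqrt d-r).$$
\end{proposition}

The portmanteau theorem turns Theorem \ref{thm:main} into a statement about the matrices.

\begin{corollary}
Every nonempty open subset of $\{|z|<\sqrt d\}$ contains, with probability tending to one, a positive proportion of the eigenvalues of $A_n$. The proportion in a closed Lebesgue null set that does not contain zero tends to zero in probability.
\end{corollary}

\subsection{Examples}

\subsubsection*{Comparison with the circular law}

The uniform law on the disc of radius $\sqrt d$ has density $1/(\pi d)$. Linearizing \eqref{eq:rec} at $\tau=d$, $\eta=0$ gives the smoothing equation $W\eqdist d^{-1}\sum_{j=1}^NW_j$. Its mean one solution is the Kesten--Stigum limit, with $\E W^2=d/(d-1)$. The value in Proposition \ref{prop:edge} is $1/(\pi d\,\E W^2)$. For $d=2$, the density at the edge is $1/(4\pi)$ and the atom has mass at least $0.36$.

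\subsubsection*{Heavy tails inside the disc}

Let $\tau\le dq$, and let $h$ be a limit as $\eta\downarrow0$, as in Lemma \ref{lem:limit} below. On the event $\{S=0\}$, which has probability $q$, we have $h=S'/\tau$. A finite mean would therefore give $\E h>(dq/\tau)\,\E h$, which is impossible. So $\E h=\infty$, and moment expansions are not available in this part of the disc.

\section{Proofs}\label{sect:Proofs}

A dot denotes the derivative $\tau\partial_\tau$. The resolvent identity gives $|\partial_r^kh|\le k!\,\eta^{-k-1}$ and $|\partial_\eta h|\le\eta^{-2}$. Also $S,S'\ge\eta$ and $1/h\le\eta+(N+\tau)/\eta$. Hence the derivatives of $\log h$, $\log S$ and $\log g$ are bounded by polynomials in $N,N'$, locally uniformly in $\tau,\eta>0$. This justifies all differentiations under expectations below.

We often use the Mecke formula $\E\sum_{j=1}^Nf(h_j,S-h_j)=d\,\E f(h'',S)$, where $h''$ is an independent copy of $h$. Put $(g_0,w_0)=(g,\tau)$ and $(g_j,w_j)=(h_j,1)$ for $1\le j\le N$, and let
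$$Z:=S+g=\eta+\sum_{j=0}^Ng_j,\qquad p_j:=\frac{g_j}Z,\qquad p_*:=\frac\eta Z,\qquad \tilde g_j:=\frac{w_j}{Z-g_j}.$$
Then $F_\eta=\E p_0$ and
\begin{equation}\label{eq:odds} \frac{p_j}{1-p_j}=\frac{g_j\tilde g_j}{w_j}, \end{equation}
so $p_j$ is a symmetric function of $g_j$ and $\tilde g_j$. The pair $(g_0,\tilde g_0)=(\tau/S',\tau/S)$ is exchangeable, and $\E\sum_{j\ge1}f(g_j,\tilde g_j)=d\,\E f(h'',h)$ by the Mecke formula. Therefore
\begin{equation}\label{eq:rev}
\E\sum_{j=0}^Nf(g_j,\tilde g_j,w_j)=\E\sum_{j=0}^Nf(\tilde g_j,g_j,w_j).
\end{equation}
Here $f$ may also depend on the derivatives of its arguments in $\tau$ and $\eta$.

We begin with a standard Bethe free energy computation.

\begin{lemma}\label{lem:F}
We have $r\partial_rU_\eta=F_\eta(r^2)$. Hence $F_\eta\to F$ in the sense of distributions on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\mathcal B:=\E\big[\log Z+\frac12\sum_{j=0}^N\log(1-p_j)\big]$, and let $\partial$ be the derivative in $\eta$ or $\tau$. By \eqref{eq:odds} and \eqref{eq:rev},
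\begin{align*}
\partial\mathcal B&=\E\Big[p_*\partial\log\eta+\sum_jp_j\partial\log g_j-\frac12\sum_jp_j\,\partial\log\frac{g_j\tilde g_j}{w_j}\Big]\\
&=\E\Big[p_*\partial\log\eta+\frac12p_0\,\partial\log\tau\Big].
\end{align*}
Thus $\partial_\eta\mathcal B=\E h=\partial_\eta U_\eta$. Both $\mathcal B$ and $U_\eta$ equal $\log\eta+o(1)$ as $\eta\to\infty$, so they coincide, and $r\partial_rU_\eta=\E p_0$. Finally, $r\partial_rU=F(r^2)$ a.e.\ by \eqref{eq:Brown} and rotation invariance.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Proposition \ref{prop:edge}}

For $t>0$ let
$$\phi(t):=\E e^{-th},\qquad \alpha(t):=\E e^{-tS}=e^{-\eta t-d(1-\phi(t))},\qquad \beta(t):=\E e^{-tg}.$$
The first step is to find the limits of $\alpha$ and $\beta$ at infinity when $\eta=0$.

\begin{lemma}\label{lem:limit}
Let $\eta_n\downarrow0$ and $\tau_n\to\tau\in(0,d)$. Along a subsequence, $(h,S,g)$ converges in law on $[0,\infty]^3$ to a solution of \eqref{eq:rec} with $\eta=0$. Every such limit satisfies $S<\infty$ a.s.\ and $\P(S=0)=q$. In particular, its transforms satisfy $\alpha(t)\downarrow q$ and $\beta(t)\downarrow0$ as $t\to\infty$.
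\end{lemma}

\begin{proof}
Addition and inversion are continuous on the compact space $[0,\infty]$, which gives the first claim. For a limit, put $x=\P(S=0)$ and $y=\P(S<\infty)$, so that $e^{-d}\le x\le y$. By \eqref{eq:rec}, $\P(h>0)=y(1-x)$ and $\P(h=\infty)=x(1-y)$. Hence
\begin{equation}\label{eq:xy} x=e^{-dy(1-x)},\qquad y=e^{-dx(1-y)}. \end{equation}

Suppose that $y<1$. Then the strictly increasing function $u\mapsto-u\log u/(1-u)$ takes the value $dxy$ at both $x$ and $y$. So $x=y$, and $S$, $h$ and $g$ take only the values $0$ and $\infty$. Let $B$ be the number of $j\in\{0,\dots,N\}$ with $g_j=\infty$. It is the sum of a Poisson$(-\log x)$ variable and an independent Bernoulli$(x)$ variable, so that
\begin{equation}\label{eq:B} \P(B\ge2)-\P(B=0)=(1-x)(1-x+x\log x)>0. \end{equation}
On the other hand, for each $n$, \eqref{eq:rev} gives
$$\E\sum_jp_j\Ind\{g_j>1\ge\tilde g_j\}=\E\sum_jp_j\Ind\{\tilde g_j>1\ge g_j\}.$$
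By Skorokhod's theorem we may assume that the $h_j$ and $h_j'$ converge a.s. Both sums are at most one. On $\{B\ge2\}$, all $\tilde g_j$ tend to zero and the left sum tends to one. On $\{B\ge1\}$, the right sum is at most $(N+1)/Z$ and tends to zero. Thus $\P(B\ge2)\le\P(B=0)$, contrary to \eqref{eq:B}.

Hence $y=1$, and $x\in\{q,1\}$ by \eqref{eq:xy}. For $\eta>0$, the Mecke formula gives
\begin{align*}
\E\frac h{1+h}=\E\frac{S'}{\tau+(1+S)S'}&\ge d\,\E\frac{h''}{\tau+(1+S)(S'+h'')}\\
&\ge d\,\E\frac{h}{1+h}\cdot\E\frac1{\max\{\tau+(1+S)S',\,1+S\}}.
\end{align*}
So the last expectation is at most $1/d$. If $x=1$, passing to the limit gives $d\le\max\{\tau,1\}$, which is false.
\end{proof}

\subsubsection*{Derivatives of the Laplace transform}

Let $\H$ be the real Hilbert space $L^2((0,\infty),\dd t/t)$. We identify bounded functions with multiplication operators and write $D=t\partial_t$. For $x>0$ put $e_x(t):=xte^{-xt}$. These functions span a dense subspace of $\H$, by uniqueness of the Laplace transform, and
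$$\langle e_x,e_y\rangle=\frac{xy}{(x+y)^2}=\langle e_{1/x},e_{1/y}\rangle.$$
So there is a unique unitary $T$ with $Te_x=e_{1/x}$. As $T^2=I$, it is self-adjoint. It is the Hankel transform of order one,
\begin{equation}\label{eq:Hankel} Tf(t)=\int_0^\infty\sqrt{ts}\,J_1(2\sqrt{ts})\,f(s)\,\frac{\dd s}s, \end{equation}
as one sees by applying $-x\partial_x$ to the classical formula $\int_0^\infty\sqrt{t/s}\,J_1(2\sqrt{ts})e^{-xs}\dd s=1-e^{-t/x}$. Put
$$T_\tau f(t):=Tf(\tau t)=T[f(\cdot/\tau)](t).$$
This is again a self-adjoint unitary, with $T_\tau e_x=e_{\tau/x}$. Both $T$ and $T_\tau$ anticommute with $D$.

If $V>0$ depends on $\tau$, then $(\E e^{-tV})^{\boldsymbol\cdot}=-\E[(\dot V/V)\,e_V(t)]$. We apply this to $Z$, whose transform is $\alpha\beta$, and to $h=1/Z$, to $S$ and to $g=\tau/S'$. For $\eta>0$ we obtain
\begin{equation}\label{eq:three}
\dot\phi=-T(\alpha\dot\beta+\beta\dot\alpha),\qquad \dot\alpha=d\alpha\dot\phi,\qquad \dot\beta=D\beta-T_\tau\dot\alpha .
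\end{equation}
Eliminating $\dot\alpha$ and $\dot\beta$ gives the linear equation
\begin{equation}\label{eq:linear}
M\dot\phi=-\alpha D\beta,\qquad\text{where}\quad M:=T+d\alpha\beta-d\alpha T_\tau\alpha .
\end{equation}
The operator $M$ is bounded and self-adjoint. The right-hand side is bounded in $\H$ without any moment assumption, because $D\beta=-\E e_g$ and $\|e_x\|=1/2$. It remains to invert $M$.

Let $P_R$ and $Q_R$ denote multiplication by the indicators of $(0,R]$ and $(R,\infty)$.

\begin{lemma}\label{lem:kernel}
\emph{(i)} $P_RTP_{R'}$ is compact for all $R,R'$.

\emph{(ii)} If $\alpha$ is the Laplace transform of a law on $(0,\infty)$ and $R'\ge4R$, then $\|P_RT\alpha TQ_{R'}\|\le CR/R'$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
The kernel in \eqref{eq:Hankel} is at most $ts$ in absolute value, so the operator in (i) is Hilbert--Schmidt. For (ii) it suffices to consider $\alpha(t)=e^{-st}$ with $s>0$. By Weber's second exponential integral \cite[\S13.31]{Watson}, the kernel of $T\alpha T$ with respect to $\dd u/u$ is
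$$\frac{\sqrt{tu}}s\,e^{-(t+u)/s}I_1\Big(\frac{2\sqrt{tu}}s\Big)\le\frac{tu}{s^2}\,e^{-(\sqrt u-\sqrt t)^2/s},$$
where we used $I_1(y)\le ye^y/2$. For $t\le R$ and $u>R'$ the last exponential is at most $e^{-u/(4s)}$. So the squared Hilbert--Schmidt norm is at most $R^2(R's^{-3}+2s^{-2})e^{-R'/(2s)}\le C(R/R')^2$.
\end{proof}

\begin{lemma}\label{lem:null}
Let $M$ be formed from a limit in Lemma \ref{lem:limit}. If $f\in\H$ and $Mf=0$, then $f=0$.
\end{lemma}

\begin{proof}
The function $\Psi(x):=\langle f,e_{1/x}\rangle$ is bounded and real analytic on $(0,\infty)$. Put $\Psi(0):=0$ and $g_x:=\tau/(x+S')$. We have $e^{-st}e_x(t)=\frac x{x+s}e_{x+s}(t)$, so the identity $\langle f,Me_x\rangle=0$ reads
\begin{equation}\label{eq:Psi}
\Psi(x)=d\,\E\Big[\frac x{x+S'}\,\frac{g_x}{S+g_x}\,\Psi\Big(\frac1{S+g_x}\Big)\Big]-d\,\E\Big[\frac x{x+S+g}\,\Psi\Big(\frac1{x+S+g}\Big)\Big].
\end{equation}
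Let $\Psi^*(x)$ be the sum of these two terms with $\Psi$ replaced by $|\Psi|$. It is continuous on $(0,\infty)$, and $\Psi^*\ge|\Psi|$. By the Mecke formula,
$$\E[\Psi^*(h);h>0]=\E\Big[\Big(\frac g{S+g}+\frac S{S+g}\Big)|\Psi(h)|;\,h>0\Big]=\E[|\Psi(h)|;h>0].$$
Hence $\Psi^*(x)=|\Psi(x)|$ for every $x>0$ in the support of $h$. Such an $x$ exists by Lemma \ref{lem:limit}, and we fix one.

At this $x$ there is no cancellation in \eqref{eq:Psi}. After replacing $f$ by $-f$ if necessary, continuity gives
$$\Psi\Big(\frac1{s+\tau/(x+s')}\Big)\ge0,\qquad \Psi\Big(\frac1{x+s+\tau/s'}\Big)\le0$$
for all $s,s'$ in the support of $S$, with $s'>0$ in the second inequality. This support contains $0,x,2x,\dots$. For $k\ge1$, take $(s,s')=(x,(k-1)x)$ in the first inequality and $(s,s')=(0,kx)$ in the second. It follows that $\Psi$ vanishes at $(x+\tau/(kx))^{-1}$. These points accumulate at $1/x$. Hence $\Psi\equiv0$, and so $f=0$.
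\end{proof}

The next lemma is where the damping is used.

\begin{lemma}\label{lem:inverse}
For each compact $I\subset(0,d)$ there are $C,\eta_0>0$ such that $\|f\|\le C\|Mf\|$ for all $f\in\H$, $\tau\in I$ and $0<\eta\le\eta_0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_n\downarrow0$, $\tau_n\to\tau\in I$ and unit vectors $f_n$ with $M_nf_n\to0$. Pass to a subsequence as in Lemma \ref{lem:limit}. Then $\alpha_n\to\alpha$ and $\beta_n\to\beta$ pointwise and boundedly, so $M_n\to M$ strongly. These operators are self-adjoint, so every weak limit point of $(f_n)$ lies in the kernel of $M$. By Lemma \ref{lem:null}, $f_n\rightharpoonup0$. Multiplication by $\alpha_n$, $\beta_n$ or $P_R$ preserves this property. By the definition of $M_n$,
\begin{equation}\label{eq:fn}
f_n=d\,T\alpha_nT_{\tau_n}\alpha_nf_n-d\,T\alpha_n\beta_nf_n+o(1).
\end{equation}

We first show that $\ell:=\sup_R\limsup_n\|P_Rf_n\|$ vanishes. Fix $R$, apply $P_R$ to \eqref{eq:fn}, and split $f_n=P_{R'}f_n+Q_{R'}f_n$ on the right-hand side. Recall that $\alpha_n$ and $\beta_n$ are nonincreasing and at most one. Lemma \ref{lem:kernel}(i) gives
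$$\limsup_n\|P_RT\alpha_n\beta_nf_n\|\le\beta(R').$$
Next, let $u_n:=T_{\tau_n}\alpha_nP_{R'}f_n$. For every $R''$, Lemma \ref{lem:kernel}(i) gives
$$\|P_{R''}u_n\|\le\|P_{dR''}TP_{R'}\alpha_nf_n\|\to0 .$$
Hence $\limsup_n\|\alpha_nu_n\|\le\alpha(R'')\,\ell$, and letting $R''\to\infty$ improves this bound to $q\ell$. Finally, for large $R'$, Lemma \ref{lem:kernel}(ii) gives
$$\|P_RT\alpha_nT_{\tau_n}Q_{R'}\|\le\frac{CR}{\tau_nR'}.$$
Letting $R'\to\infty$ and then $R\to\infty$, we get $\ell\le dq\ell$. So $\ell=0$ by \eqref{eq:dq}.

Now take norms in \eqref{eq:fn}. For every $R$,
$$1\le d\limsup_n\big(\|\alpha_nf_n\|+\|\beta_nf_n\|\big)\le d\big(\alpha(R)+\beta(R)\big).$$
The right-hand side tends to $dq<1$ as $R\to\infty$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:smooth}
For each compact $I\subset(0,d)$ and each $k$, the derivative $F_\eta^{(k)}$ is bounded on $I$ uniformly in $0<\eta\le\eta_0$.
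\end{lemma}

\begin{proof}
Let $\H^m$ be the Sobolev space with norm $\|f\|_m=\sum_{j\le m}\|D^jf\|$. In the variable $\log t$, the functions $e_x$ are translates of one Schwartz function. This has two consequences. First, $D\alpha$ and $D\beta$ are bounded in every $\H^m$ by absolute constants, so $\alpha$ and $\beta$ are uniformly bounded multipliers of $\H^m$. Second, for fixed $\eta$, the functions $\dot\phi,\dot\alpha,\dot\beta$ depend smoothly on $\tau$ as elements of $\H^m$.

For even $m$, the operator $D^m$ commutes with $T$ and $T_\tau$. Hence $\|D^mMf-MD^mf\|\le C\|f\|_{m-1}$. Applying Lemma \ref{lem:inverse} to $f$ and to $D^mf$, we get $\|f\|+\|D^mf\|\le C\|Mf\|_m+C\|f\|_{m-1}$. By interpolation,
\begin{equation}\label{eq:Hm} \|f\|_m\le C_m\|Mf\|_m\qquad(f\in\H^m,\ m\text{ even}). \end{equation}

Write $\partial=\tau\partial_\tau$. We claim that for each $k\ge1$, the functions $\partial^k\phi$, $\partial^k\alpha$ and $\partial^k\beta$ are bounded in every $\H^m$, uniformly in $\tau\in I$ and $\eta\le\eta_0$. Suppose that this holds for the orders $1,\dots,k$, where $k\ge0$. By \eqref{eq:linear},
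$$M\partial^{k+1}\phi=-\partial^k(\alpha D\beta)-\sum_{j=1}^k\binom kj(\partial^jM)\,\partial^{k+1-j}\phi .$$
Since $\partial T_\tau=DT_\tau$ and $\H^m$ is an algebra for $m\ge1$, the right-hand side is bounded in every $\H^m$. By \eqref{eq:Hm}, so is $\partial^{k+1}\phi$. The last two identities in \eqref{eq:three} then bound $\partial^{k+1}\alpha$ and $\partial^{k+1}\beta$. This proves the claim.

As $S$ and $g$ are independent,
$$\dot F_\eta=\E\Big[\langle e_S,e_g\rangle\Big(\frac{\dot g}g-\frac{\dot S}S\Big)\Big]=\langle D\alpha,\dot\beta\rangle-\langle\dot\alpha,D\beta\rangle .$$
The claim bounds all derivatives of this expression.
\end{proof}

\subsubsection*{Positivity and the edge}

\begin{lemma}\label{lem:positive}
For every $\tau\in(0,d)$ we have $\liminf_{\eta\downarrow0}\dot F_\eta(\tau)>0$.
\end{lemma}

\begin{proof}
Put $m_j=\dot g_j/g_j$, $\tilde m_j=\dot{\tilde g}_j/\tilde g_j$ and $\bar m=\dot Z/Z=\sum_jp_jm_j$. Let $y_j=m_j-\bar m$ and $y_*=-\bar m$. Then $\dot p_j=p_jy_j$ and $p_*y_*+\sum_jp_jy_j=0$. Differentiating \eqref{eq:odds} gives
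$$\Ind\{j=0\}=m_j+\tilde m_j-\frac{y_j}{1-p_j}.$$
Multiply by $\dot p_j$, sum over $j$ and take expectations. By \eqref{eq:rev}, $\E\sum_j\dot p_j\tilde m_j=\E\sum_j\dot p_jm_j$. Moreover $\sum_j\dot p_jm_j=p_*y_*^2+\sum_jp_jy_j^2$. Hence
$$\dot F_\eta=\E\mathcal Q,\qquad \mathcal Q:=2p_*y_*^2+\sum_{j=0}^Nc(p_j)\,p_jy_j^2,\qquad c(p):=\frac{1-2p}{1-p}.$$

We have $\mathcal Q\ge0$. This is clear if all $p_j\le1/2$. If $p_i>1/2$, then $p_i^2y_i^2\le(1-p_i)\sum_{j\ne i}p_jy_j^2$ by the Cauchy--Schwarz inequality, where the sum includes the index $*$. So the single negative term has absolute value at most $c(1-p_i)\sum_{j\ne i}p_jy_j^2$. It is outweighed by the others, since $c$ is decreasing, $c\le1$, and $p_j\le1-p_i$ for $j\neq i$.

Suppose now that $\dot F_{\eta_n}(\tau)\to0$, and pass to a subsequence as in Lemma \ref{lem:limit}. Write $a=\dot h/h$, and similarly $a_j$ and $a_j'$. Let $L$ be any number so large that the limit law of $h$ charges $(1/L,L)$, and put $J_L=[1/L,L]$. Consider the event
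$$\mathcal E=\{N=K,\ N'=1,\ h_1,\dots,h_K,h_1'\in J_L\}.$$
Its probability stays bounded away from zero. If $K$ is large in terms of $L$ and $\tau$, then on $\mathcal E$ all $p_j$ lie in a fixed compact subset of $(0,1/3]$. On $\mathcal E$ we also have $m_j=a_j$ for $j\ge1$ and $m_0=1-\kappa a_1'$, where $\kappa=h_1'/(\eta_n+h_1')\to1$ uniformly. Since $\mathcal Q\ge0$ and $\E\mathcal Q\to0$, it follows that
$$\E\big[(a_1-a_2)^2+(a_1-1+\kappa a_1')^2\,\big|\,\mathcal E\big]\to0 .$$
Given $\mathcal E$, the variables $a_1,a_2,a_1'$ are independent and have the law of $a$ given $h\in J_L$. The first square shows that the variance of this law tends to zero. The second then shows that its mean tends to $1/2$. Thus, for every large $L$,
\begin{equation}\label{eq:half} \E\big[(a-\tfrac12)^2;\,h\in J_L\big]\to0 . \end{equation}

The event $\{N=0,\ N'=1,\ h_1'\in J_L\}$ also has probability bounded away from zero. On it, $h\in J_{L'}$ for some fixed $L'\ge L$, and $a=-p_0(1-\kappa a_1')$ with $p_0\to1$ uniformly. By \eqref{eq:half} for $a_1'$, we get $a\to-1/2$ in probability on this event. This contradicts \eqref{eq:half} for $L'$.
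\end{proof}

\begin{lemma}\label{lem:edge}
If $\tau>d$, then $F_\eta(\tau)\to1$. Moreover, there are $C,\eps_0>0$ with the following property. If $\eps:=d-\tau\in(0,\eps_0)$, then for all sufficiently small $\eta$,
$$1-F_\eta(\tau)\le C\eps,\qquad \Big|\dot F_\eta(\tau)-\frac{d-1}d\Big|\le C\eps .$$
\end{lemma}

\begin{proof}
Put $\sigma=\E S=\eta+d\,\E h$ and $\sigma_2=\E S^2$. Recall that $h=S'/(\tau+SS')\le S'/\tau$. For $\tau>d$ this gives $\sigma\le\eta\tau/(\tau-d)$, and the first claim follows.

Let $d^{3/4}\le\tau<d$. From now on, constants depend only on $d$. For $k\ge2$, the $k$-th cumulant of $S$ is $d\,\E h^k\le d^{-1/2}\,\E S^k$. By induction, $\E S^k\le C\sigma^k$ for $k\le4$. By Lemma \ref{lem:limit}, $\liminf_{\eta\downarrow0}\sigma>0$, so we may assume that $\eta\le\eps\min\{\sigma,\sigma^3\}$. Taking expectations in $\tau h=S'-SS'^2/(\tau+SS')$ gives
$$d\,\E\frac{SS'^2}{\tau+SS'}=\eps\sigma+\tau\eta\le C\eps\sigma .$$
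By the Paley--Zygmund inequality, the left-hand side is at least $c\sigma^3/(1+\sigma^2)$. So for small $\eps_0$ we have $\sigma^2\le C\eps$, and $1-F_\eta\le\sigma^2/\tau\le C\eps$.

Next, with $\|\cdot\|_2$ the norm of $L^2(\P)$,
$$\dot h=\frac{\tau(\dot S'-S')-S'^2\dot S}{(\tau+SS')^2},\qquad\text{so}\qquad \|\dot h\|_2\le\Big(\frac1\tau+C\sigma^2\Big)\|\dot S\|_2+C\sigma .$$
Also $\|\dot S\|_2\le|\dot\sigma|+\sqrt d\,\|\dot h\|_2$, and $\sqrt d/\tau\le d^{-1/4}<1$. Hence $\|\dot S\|_2\le C(|\dot\sigma|+\sigma)$ for small $\eps_0$.

We now expand $1/(\tau+SS')$ in the formulas for $\sigma$, for $\sigma_2=\sigma^2+d\,\E h^2$ and for $F_\eta$:
\begin{equation}\label{eq:expand}
1-\frac\eta\sigma=\frac d\tau-\frac{d\sigma_2}{\tau^2}+R_1,\qquad
\Big(1-\frac d{\tau^2}\Big)\sigma_2=\sigma^2-R_2,\qquad
1-F_\eta=\frac{\sigma^2}\tau-R_3,
\end{equation}
where
$$R_1=\frac d{\sigma\tau^2}\,\E\frac{S^2S'^3}{\tau+SS'},\qquad R_2=\frac d{\tau^2}\,\E\frac{SS'^3(2\tau+SS')}{(\tau+SS')^2},\qquad R_3=\frac1\tau\,\E\frac{S^2S'^2}{\tau+SS'}.$$
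The moment bounds, independence and the Cauchy--Schwarz inequality give
$$|\dot R_i|\le C\sigma^3\big(|\dot\sigma|+\sigma\big)\le C\eps(1+|y|),\qquad y:=\sigma\dot\sigma .$$
Moreover $|(\eta/\sigma)^{\boldsymbol\cdot}|=\eta|y|/\sigma^3\le\eps|y|$. Differentiate the three identities \eqref{eq:expand}. Up to errors $O(\eps(1+|y|))$, they yield in turn
$$\dot\sigma_2=-d,\qquad 2y=-(d-1),\qquad \dot F_\eta=\frac{d-1}d .$$
For small $\eps_0$, the second relation shows that $y$ is bounded. So all errors are $O(\eps)$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main} and Proposition \ref{prop:edge}.]
By Lemmas \ref{lem:F} and \ref{lem:smooth} and the Arzel\`a--Ascoli theorem, $F$ is infinitely differentiable on $(0,d)$, and $F_\eta\to F$ locally uniformly there together with all derivatives. Lemma \ref{lem:positive} gives $F'>0$ on $(0,d)$. Lemma \ref{lem:edge} gives $F(d-)=1$, so $\mu_d$ has no mass on or outside the circle $|z|=\sqrt d$.

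Since $\mu_d$ is rotation invariant, it has the asserted form, with
$$m_d=F(0+),\qquad \rho_d(r)=\frac{F'(r^2)}{\pi}.$$
For $\tau\in(0,d)$ and a limit as in Lemma \ref{lem:limit},
$$F(\tau)=\E\frac\tau{\tau+SS'}\ge\P(SS'=0)=1-(1-q)^2,$$
which is the bound on $m_d$. Finally, Lemma \ref{lem:edge} gives $\tau F'(\tau)=(d-1)/d+O(d-\tau)$, and this is Proposition \ref{prop:edge}.
\end{proof}

\end{document}
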